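\documentclass[11pt,a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\w}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\BS}{BS}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{defi}[lem]{Definition}
\newtheorem{remark}[lem]{Remark}
\setlist[enumerate]{label={(\alph*)}}
\numberwithin{equation}{section}

\title{The Cauchy problem for axisymmetric measure vorticity in 3D Navier--Stokes}
\author{Claude}
\date{Autonomous unpublished manuscript}

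\begin{document}
\maketitle

\begin{abstract}
We study axisymmetric Navier--Stokes flows whose initial azimuthal vorticity is an arbitrary finite measure. In $\RR^3$ and without swirl, we prove that there is exactly one global solution whose vorticity stays bounded in $L^1$ of the meridian half-plane. Nothing is assumed on the size, sign, number or position of the circular filaments contained in the measure. This settles the uniqueness problem left open by Gallay and \v{S}ver\'ak. We also obtain local well-posedness with swirl of any size, and global well-posedness with swirl and no-slip walls in containers that do not meet the axis. One auxiliary lemma adapts the idea, used in \cite{GH23} for a helical filament, that symmetric fields obey planar estimates on domains which are not symmetric.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}
Our subject is the viscous evolution of coaxial vortex rings with zero initial thickness. The fluid has unit viscosity and obeys
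\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\pa_tu+u\cdot\na u-\Delta u+\na p=0,\qquad \dv u=0\qquad\text{in }\DD\times(0,T),\\
&u|_{\pa\DD}=0,\qquad u|_{t=0}=u_0,
\end{aligned}
\right.
\end{equation}
where $\DD\subset\RR^3$ is invariant under rotations about the vertical axis. An axisymmetric velocity has cylindrical components $u_z,u_r,u_\theta$ that depend only on the point $x=(z,r)$ of the half-plane $\Omega=\RR\times(0,\infty)$. If the swirl $u_\theta$ vanishes, then $\curl u=\w e_\theta$ with $\w=\pa_zu_r-\pa_ru_z$, and
\begin{equation}\label{vort}
\pa_t\w+\pa_z(u_z\w)+\pa_r(u_r\w)=\pa_z^2\w+\pa_r^2\w+\pa_r(\w/r).
\end{equation}

We take as initial azimuthal vorticity a finite signed measure,
\begin{equation}\label{data}
\w(t)\,dz\,dr\rightharpoonup\mu\qquad\text{as }t\to0.
\end{equation}
The total variation $\norm\mu$ is invariant under the scaling of \eqref{NS}. An atom $\alpha\delta_a$ of $\mu$ is a circular vortex filament with circulation $\alpha$. Its kinetic energy is infinite, and for large $\alpha$ it lies outside the small data theory of \cite{GM}.

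The corresponding planar problem is solved. Solutions exist for every finite measure \cite{Cottet,GMO}, and \cite{GMO} proves uniqueness when the atomic part is small. Gallay and Wayne \cite{GW} showed that one atom of any size generates only the Lamb--Oseen vortex; see also \cite{GGL}. Gallagher and Gallay \cite{GG} then proved uniqueness for all finite measures, and a second proof appears in \cite{BM}. With no-slip walls, small atomic parts are treated in \cite{MY,Abe}, and one large point vortex in a half-plane in \cite{DG}.

Regular axisymmetric flows without swirl are global \cite{Lad,UY}. Feng and \v{S}ver\'ak \cite{FS} constructed a solution issued from a circular filament. Gallay and \v{S}ver\'ak proved well-posedness for $\mu\in L^1(\Omega)$ and for measures with small atomic part \cite{GS15}, and later uniqueness for a single filament with any circulation \cite{GS19}. L\'evy and Liu \cite{LL} extended this to finitely many filaments of the same sign. These works leave open the analogue of the Gallagher--Gallay theorem, namely uniqueness for every finite measure. The local theory of Bedrossian, Germain and Harrop-Griffiths \cite{BGH} covers smooth closed filaments without symmetry, but its uniqueness statement concerns solutions already known to be close to the Lamb--Oseen vortex.

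Helical flows with finite energy are globally regular even with swirl \cite{MTL}. Gancedo and Hidalg\mbox{o-T}orn\'e \cite{GH23} obtained global well-posedness for a helical filament, and in \cite{GH26} for helical $L^1$ vorticity. In \cite{GH23} they linearize about the Lamb--Oseen vortex for short times. They then continue the solution with a planar inequality for helical fields, valid on cylinders that the symmetry does not preserve, uniformly in their position. Its proof measures how much of each orbit lies inside the cylinder.

Here we prove the axisymmetric Gallagher--Gallay theorem; a similar orbit count for rotations gives our kernel bounds. The measure may change sign, may have infinitely many atoms accumulating at the axis or at infinity, and need not have finite impulse. To our knowledge the result is new already for two large filaments of opposite sign. We also treat swirl and walls.

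\subsection{General notation}
Points of $\RR^3$ are written $X,Y$, and $\Pi(X)=(z,r)$ is the meridian projection. For $y\in\Omega$, $C_y=\Pi^{-1}(y)$ is the circle through $y$. We work in two settings:
\begin{itemize}
\item the \emph{whole space}, where $\DD=\RR^3$ and $\Sigma=\Omega$;
\item a \emph{container}, where $\DD=\Pi^{-1}(\Sigma)$ and $\Sigma$ is a bounded smooth domain with $\overline\Sigma\subset\Omega$.
\end{itemize}
Axisymmetric vector and tensor fields are identified with their cylindrical components. The norm $\norm{\cdot}_p$ is that of $L^p(\Sigma,dz\,dr)$, with no weight. Weak convergence of measures on $\Omega$ is tested against $C_c(\Omega)$. We write $A\lesssim B$ for $A\le CB$.

The Stokes semigroup and the Leray projection of $\DD$ are $S(t)$ and $\PP$; in the whole space $S(t)=e^{t\Delta}$. For a tensor $F$ we put
\[
I[F](t)=-\int_0^tS(t-s)\PP\dv F(s)\,ds.
\]
With $\Phi_t=e^{t\Delta}(4\pi|X|)^{-1}$, the Biot--Savart field of $\mu$ and its heat flow are
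\begin{equation}\label{BS}
e^{t\Delta}\BS[\mu](X)=\int_\Omega k_t(X,y)\,d\mu(y),\qquad
k_t(X,y)=\int_{C_y}\na\Phi_t(X-Y)\times e_\theta(Y)\,ds(Y),
\end{equation}
for $t\ge0$. The planar Lamb--Oseen vorticity and velocity are
\[
G_t(y)=\frac1{4\pi t}e^{-|y|^2/4t},\qquad
V_t(y)=\frac{y^\perp}{2\pi|y|^2}\big(1-e^{-|y|^2/4t}\big).
\]
Note that $|V_t(y)|\lesssim(|y|+\sqrt t)^{-1}$. Finally, $\alpha_a=\mu(\{a\})$, and
\[
V^\mu(x,t)=\sum_a\alpha_aV_t(x-a)
\]
is regarded as an axisymmetric field without swirl.

\subsection{Statement of results and outline of the proof}
Let $\mu$ be a finite measure on $\Sigma$. Let $v_0\in L^2(\Sigma)$ be axisymmetric and divergence free, and tangent to $\pa\DD$ in a container. The swirl of $v_0$ is arbitrary. We consider
\begin{equation}\label{u0}
u_0=\PP\BS[\mu]+v_0,\qquad u^L(t)=S(t)u_0,
\end{equation}
where $\PP$ can be omitted in the whole space.

\begin{defi}\label{def:mild}
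An axisymmetric field $u$ is a mild solution on $(0,T]$ if
\[
\sup_{0<t\le T}\big(t^{1/8}\norm{u(t)}_{8/3}+t^{1/2}\norm{u(t)}_\infty\big)<\infty
\qquad\text{and}\qquad u=u^L+I[u\otimes u].
\]
\end{defi}

\begin{theo}[Local well-posedness with swirl]\label{theo:local}
In the whole space or in a container, for any data \eqref{u0} there are $T>0$ and a mild solution on $(0,T]$ such that
\begin{equation}\label{oseen}
\lim_{t\to0}\sqrt t\,\norm{u(t)-V^\mu(t)}_\infty=0.
\end{equation}
Two mild solutions satisfying \eqref{oseen} agree as long as both exist.
\end{theo}

The difficulty is that the linearization about $u^L$ is not small. In \cite{GG} the vorticity is split into one piece for each large atom and a remainder, and each piece has its own norm. We do not split the solution. We measure $u-u^L$ in $L^{4/3}(\Sigma)$, where it is $O(t^{1/4})$, and invert the linearized operator by a compactness argument. A failure of the inverse bound would produce a solution of the planar equation linearized about one Lamb--Oseen vortex that vanishes at $t=0$. Proposition \ref{prop:liouville} rules this out.

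The use of a weaker Lebesgue exponent for the difference of two mild solutions is familiar from the uniqueness theory in $L^3$; see \cite{FLT}. Proving linear estimates by rescaling and a Liouville theorem is in the spirit of \cite{Simon}. Sections \ref{sec:scheme} and \ref{sec:local} carry out this plan.

Away from the axis the energy controls the solution at later times, as in \cite{Lad}. This gives a global result that allows both swirl and walls.

\begin{theo}[Global well-posedness in a container]\label{theo:container}
In a container, the solution of Theorem \ref{theo:local} exists and is smooth for all $t>0$.
\end{theo}

\begin{remark}
The proofs of Theorems \ref{theo:local} and \ref{theo:container} also apply to planar flows in a bounded smooth domain with no-slip boundary and arbitrary measure vorticity. One takes $\BS$ to be the planar Biot--Savart law, so that $e^{t\Delta}\BS[\delta_a]=V_t(\cdot-a)$, and deletes the swirl and the terms containing $1/r$.
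\end{remark}

In the whole space and without swirl, condition \eqref{oseen} is automatic. We use the solution class of \cite{GS19}.

\begin{defi}\label{def:L1}
A function $\w\in C((0,T);L^1(\Omega)\cap L^\infty(\Omega))$ is an $L^1$ solution with initial vorticity $\mu$ if
\begin{enumerate}
\item it solves \eqref{vort} with $u=\BS[\w]$ in integral form: for $0<s<t<T$,
\begin{equation}\label{vortmild}
\w(t)e_\theta=e^{(t-s)\Delta}(\w(s)e_\theta)+\int_s^te^{(t-\tau)\Delta}\curl(u\times\w e_\theta)(\tau)\,d\tau;
\end{equation}
\item $\sup_{0<t<T}\norm{\w(t)}_1<\infty$, and \eqref{data} holds.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:automatic}
The velocity of every $L^1$ solution is a mild solution with $u_0=\BS[\mu]$, and it satisfies \eqref{oseen}.
\end{prop}

We prove this in Section \ref{sec:L1} by zooming in at scale $\sqrt t$. Away from the axis the limit is planar and is identified by \cite{GW}; such an argument is used for one filament in \cite{GS19}. Near the axis the flow does not become planar. There we show, with an explicit weight, that no vorticity concentrates. Section \ref{sec:global} then gives our main result.

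\begin{theo}[Global well-posedness for arbitrary measures]\label{theo:main}
For every finite signed measure $\mu$ on $\Omega$ there is an $L^1$ solution on $(0,\infty)$ with initial vorticity $\mu$, and it is the only one on any interval $(0,T)$. It is smooth and satisfies $\norm{\w(t)}_1\le\norm\mu$ and \eqref{oseen}. If $\mu_n\rightharpoonup\mu$ and $\sup_n\norm{\mu_n}<\infty$, the corresponding velocities converge in $C^\infty_{\rm loc}(\RR^3\times(0,\infty))$.
\end{theo}

All our uniqueness statements are within the axisymmetric class. With swirl in the whole space, we claim only local existence.

\section{Setting up the fixed point}\label{sec:scheme}
In this section and the next, $0<t\le T\le1$. Constants may depend on $\Sigma$, on the exponents, and on $\norm\mu+\norm{v_0}_2$ when that factor is not displayed.

\subsection{Planar estimates for axisymmetric fields}
The following lemma is the counterpart for rotations of the orbit count behind \cite[Lemma 5.4]{GH23}. The ball need not be centred on the axis, and the constant does not depend on its position or radius.

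\begin{lem}\label{lem:orbit}
Let $g\ge0$ on $\Omega$, $X\in\RR^3$ and $x=\Pi(X)$. For $\rho>0$,
\begin{equation}\label{ball}
\int_{B(X,\rho)}g(\Pi Y)\,dY\le2\pi\rho\int_{\Omega\cap\{|y-x|<\rho\}}g(y)\,dy.
\end{equation}
For $m>1$ and $\ell\ge0$,
\begin{equation}\label{kernel}
\int_{\RR^3}\frac{g(\Pi Y)}{(|X-Y|+\ell)^m}\,dY\lesssim\int_\Omega\frac{g(y)}{(|x-y|+\ell)^{m-1}}\,dy.
\end{equation}
The same holds for a positive measure $g$, if $g(\Pi Y)\,dY$ means the superposition of the arclength measures on the circles $C_y$.
\end{lem}
\begin{proof}
The left side of \eqref{ball} is the integral over $\Omega$ of $g(y)$ times the length of $C_y\cap B(X,\rho)$. This arc is empty unless $|x-y|<\rho$. It lies on the boundary of a planar convex set contained in a disc of radius $\rho$, so its length is at most $2\pi\rho$. To get \eqref{kernel}, write
\[
(|X-Y|+\ell)^{-m}=m\int_{|X-Y|}^\infty(\rho+\ell)^{-m-1}\,d\rho
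\]
and apply \eqref{ball} for each $\rho$.
\end{proof}

Since $|\na\Phi_t|\lesssim(|X|+\sqrt t)^{-2}$, the kernel in \eqref{BS} satisfies, for $y=(z',r')$,
\begin{equation}\label{kt}
|k_t(X,y)|\lesssim\min\big\{(|x-y|+\sqrt t)^{-1},\ r'/t\big\}.
\end{equation}
In particular $\BS[\mu]\in L^{2,\infty}(\Omega)$, with norm at most $C\norm\mu$. Planar bounds for the Biot--Savart and heat kernels were derived from explicit formulas in \cite{FS,GS15}. Lemma \ref{lem:orbit} also handles the pressure.

\begin{lem}[Stokes bounds]\label{lem:stokes}
For axisymmetric $f,F$ and $1<p<\infty$,
\begin{align}
\norm{S(t)\PP f}_q&\lesssim t^{-\frac1p+\frac1q}\norm f_p,&&p<q\le\infty,\label{S0}\\
\norm{S(t)\PP\dv F}_q&\lesssim t^{-\frac12-\frac1p+\frac1q}\norm F_p,&&p\le q\le\infty,\label{S1}
\end{align}
\begin{equation}\label{S2}
\sqrt t\,\norm{\na S(t)\PP\dv F}_\infty+t\,\norm{\pa_tS(t)\PP\dv F}_\infty\lesssim t^{-\frac12-\frac1p}\norm F_p.
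\end{equation}
In the whole space these hold for all $t>0$, and moreover
\begin{equation}\label{heat}
\norm{\na^ke^{t\Delta}f}_q\lesssim t^{-\frac k2-\frac1p+\frac1q}\norm f_p,\qquad1\le p\le q\le\infty.
\end{equation}
\end{lem}
\begin{proof}
In $\RR^3$ the kernel of $\na^ke^{t\Delta}\PP$ is bounded by $C(|X|+\sqrt t)^{-3-k}$ \cite[Chapter 11]{LR}. That of $\na^ke^{t\Delta}$ is bounded by $C\sqrt t(|X|+\sqrt t)^{-4-k}$. By \eqref{kernel} each operator is dominated by a planar convolution, and Young's inequality in $\RR^2$ gives the estimates.

In a container the norms of $L^p(\DD)$ and $L^p(\Sigma)$ are equivalent on axisymmetric fields. The Stokes semigroup commutes with rotations and is analytic on solenoidal $L^p$, and the domain of its generator embeds in $W^{2,p}$ \cite{Giga}. Hence
\[
\norm{S(t)\PP f}_{W^{k,p}}\lesssim t^{-k/2}\norm f_p,\qquad k=0,1,2.
\]
Duality gives \eqref{S1} for $q=p$. The cylindrical components are functions on $\Sigma$, so they obey the planar Gagliardo--Nirenberg inequalities. These and the semigroup property give the remaining cases.
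\end{proof}

\subsection{The approximate solution}
Our approximate solution is the Stokes flow $u^L$.

\begin{lem}\label{lem:uL}
For $2<q\le\infty$,
\begin{equation}\label{uLq}
\norm{u^L(t)}_q\lesssim(\norm\mu+\norm{v_0}_2)\,t^{\frac1q-\frac12}.
\end{equation}
Moreover, $\sqrt t\,\norm{u^L(t)-V^\mu(t)}_\infty\to0$ as $t\to0$.
\end{lem}
\begin{proof}
Let $\Lambda=\norm\mu+\norm{v_0}_2$, and split $\BS[\mu]+v_0\in L^{2,\infty}(\Sigma)$ at height $\Lambda t^{-1/2}$. The large part has $L^p$ norm $O(\Lambda t^{1/p-1/2})$ for $p<2$, and the small part for $p>2$. Then \eqref{S0} or \eqref{heat} gives \eqref{uLq}.

It follows that $\limsup_{t\to0}\sqrt t\norm{u^L-V^\mu}_\infty$ is a seminorm in $(\mu,v_0)$ bounded by $C\Lambda$. It vanishes when $\mu=0$ and $v_0\in L^2\cap L^4$. By density, we may assume that $v_0=0$ and that $\mu$ is either one atom or a compactly supported measure without atoms.

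\emph{Whole space.} If $\mu$ has no atoms, \eqref{kt} gives
\[
\sqrt t\norm{u^L(t)}_\infty\lesssim\sup_x|\mu|(\{|y-x|<\rho\})+\sqrt t\norm\mu/\rho.
\]
Let $t\to0$ and then $\rho\to0$.

Let $\mu=\delta_a$. Where $|x-a|\ge R\sqrt t$, both $\sqrt t\,u^L$ and $\sqrt t\,V^\mu$ are $O(1/R)$. Where $|x-a|\le R\sqrt t$, rescale the integral defining $k_t$ by $\sqrt t$. The circle converges to its tangent line. By \eqref{ball}, the part of the circle at rescaled distance more than $\rho$ contributes $O(1/\rho)$. Thus $\sqrt t\,u^L(a+\sqrt t\,y,t)$ converges, uniformly for $|y|\le R$, to the same integral over a straight line. That integral is $V_1(y)$.

\emph{Container.} Let $\Psi(t)=\Phi_t*(\mu e_\theta)$, so that $\curl\Psi=e^{t\Delta}\BS[\mu]$. Choose $\chi\in C_c^\infty(\Sigma)$ equal to $1$ near the support of $\mu$, and put $U=\curl(\chi\Psi)$. Away from the support of $\mu$, the field $\Psi$ is smooth up to $t=0$. Hence $U-\curl\Psi$ and $g=(\pa_t-\Delta)U$ are bounded on $\DD\times[0,1]$. Since $U$ is solenoidal and compactly supported in $\DD$,
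\[
u^L(t)-U(t)=S(t)\PP\big(\BS[\mu]-U(0)\big)-\int_0^tS(t-s)\PP g(s)\,ds.
\]
By \eqref{S0} with $p=4$, this is $O(t^{-1/4})$ in $L^\infty$. The claim now follows from the whole space case.
\end{proof}

\subsection{Norms and fixed point equation}
Let $X_T$ be the Banach space of axisymmetric fields with finite norm
\[
\norm f_{X_T}=\sup_{0<t\le T}\big(t^{-1/4}\norm{f(t)}_{4/3}+t^{1/2}\norm{f(t)}_\infty\big).
\]
For tensors we use
\[
[F]_T=\sup_{0<t\le T}\big(t^{1/4}\norm{F(t)}_{4/3}+t^{3/4}\norm{F(t)}_4\big).
\]
Both norms are invariant under the planar scaling.

\begin{lem}\label{lem:duhamel}
The following hold with constants independent of $T$.
\begin{enumerate}
\item $\norm{I[F]}_{X_T}\lesssim[F]_T$.
\item If $t/2\le t'\le t$ and the segment $[x,x']$ lies in $\Sigma$, then
\[
\sqrt t\,|I[F](x,t)-I[F](x',t')|\lesssim[F]_T\Big(\frac{|x-x'|^2+t-t'}t\Big)^{1/8}.
\]
\item $[f\otimes g]_T+[g\otimes f]_T\lesssim\norm f_{X_T}\sup_{t\le T}\sqrt t\norm{g(t)}_\infty$.
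\item If $t^{1/6}\norm{F(t)}_{6/5}\lesssim1$ and $t\norm{F(t)}_\infty\le\eta\le1$ on $(0,T]$, then $[F]_T\lesssim\eta^{1/10}$.
\end{enumerate}
\end{lem}
\begin{proof}
For the $L^{4/3}$ part of (a), use \eqref{S1} with $p=q=4/3$. For the $L^\infty$ part, use $p=4/3$ when $s\le t/4$ and $p=4$ when $s>t/4$.

For (b), put $h=|x-x'|+\sqrt{t-t'}$. Interpolating \eqref{S1} and \eqref{S2}, the difference of the two integrands at a time $s<t'$ is at most
\[
Ch^{1/4}(t'-s)^{-5/8-1/p}\norm{F(s)}_p.
\]
With the same choice of $p$, the integral is at most $Ch^{1/4}t^{-5/8}[F]_T$. The interval $(t',t)$ contributes at most $C(t-t')^{1/4}t^{-3/4}[F]_T$. Parts (c) and (d) follow from H\"older's inequality.
\end{proof}

Writing $u=u^L+f$, the equation in Definition \ref{def:mild} becomes
\begin{equation}\label{fixed}
f-\LL f=I[u^L\otimes u^L]+I[f\otimes f],\qquad\LL f=I[u^L\otimes f+f\otimes u^L].
\end{equation}
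By Lemma \ref{lem:duhamel}, $\LL$ is bounded on $X_T$ uniformly in $T$. Its norm need not be small.

\section{Estimates for the fixed point, local existence}\label{sec:local}

\subsection{Estimate of the error}
\begin{prop}\label{prop:error}
$\norm{I[u^L\otimes u^L]}_{X_T}\to0$ as $T\to0$.
\end{prop}
\begin{proof}
Fix a finite set $A$ of atoms. For $a\in A$ choose a cutoff $\chi_a$, radial about $a$ and equal to $1$ near $a$, so that the supports are disjoint and contained in $\Sigma$. Put
\[
Z=\sum_{a\in A}\alpha_a\chi_aV_t(\cdot-a),\qquad\eta_A=\sum_{a\notin A}|\alpha_a|.
\]
Lemma \ref{lem:uL} gives $\limsup_{t\to0}\sqrt t\norm{u^L-Z}_\infty\lesssim\eta_A$. Also $\norm{u^L}_{12/5}+\norm Z_{12/5}\lesssim t^{-1/12}$ and $\norm Z_\infty\lesssim t^{-1/2}$, uniformly in $A$. By Lemma \ref{lem:duhamel}(a),(d), for small $\eta_A$,
\[
\limsup_{T\to0}\norm{I[u^L\otimes u^L-Z\otimes Z]}_{X_T}\lesssim\eta_A^{1/10}.
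\]

As a planar field, $Z$ is a sum of circular flows with disjoint supports. It has zero planar divergence, and $Z\cdot\na Z=\na P$ for a compactly supported function $P$. Its divergence in $\RR^3$ is $Z_r/r$. Therefore
\[
\PP\dv(Z\otimes Z)=\PP g,\qquad g=Z_rZ/r,\qquad\norm{g(t)}_p\le C_{A,p}\,t^{\frac1p-1}\quad(p>1).
\]
Using \eqref{S0} with $(p,q)=(6/5,4/3)$ and $(2,\infty)$, we get $\norm{I[Z\otimes Z]}_{X_T}\le C_A\sqrt T$. Let $T\to0$, and then let $A$ exhaust the atoms.
\end{proof}

\subsection{Estimate of the linear part}
\begin{prop}\label{prop:linear}
There are $T_0,C_1>0$ such that, for $T\le T_0$, the operator $1-\LL$ is invertible on $X_T$ and its inverse has norm at most $C_1$.
\end{prop}
\begin{proof}
By the method of continuity, it is enough to prove
\[
\norm f_{X_T}\le C_1\norm{f-\vartheta\LL f}_{X_T}\qquad\text{for }T\le T_0,\ 0\le\vartheta\le1.
\]
Suppose this fails. Then there are $T_n\to0$, $\vartheta_n\to\vartheta$ and $f_n$ such that, with $e_n=\vartheta_n\LL f_n$,
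\[
\norm{f_n}_{X_{T_n}}=1,\qquad\norm{f_n-e_n}_{X_{T_n}}\to0.
\]
We claim that
\begin{equation}\label{product}
\sup_{t\le T_n}t\,\big\||u^L(t)|\,|e_n(t)|\big\|_\infty\to0.
\end{equation}
Assuming this, the same holds with $f_n$ in place of $e_n$. In addition,
\[
\big\||u^L||f_n|\big\|_{6/5}\le\norm{u^L}_{12}\norm{f_n}_{4/3}\lesssim t^{-1/6}.
\]
Lemma \ref{lem:duhamel}(a),(d) then gives $\norm{e_n}_{X_{T_n}}\to0$, a contradiction.

Suppose that \eqref{product} is false. Along a subsequence there are $t_n\le T_n$ and $x_n\in\Sigma$ at which both $\sqrt{t_n}|u^L|$ and $\sqrt{t_n}|e_n|$ are bounded below, since each factor is bounded above. By Lemma \ref{lem:uL}, $\sqrt{t_n}|V^\mu(x_n,t_n)|$ is bounded below too. Now $\sum|\alpha_a|<\infty$ and $|V_t(y)|\lesssim(|y|+\sqrt t)^{-1}$. So, along a further subsequence, there is an atom $a\in\Sigma$ with $(x_n-a)/\sqrt{t_n}\to y_*\in\RR^2$.

Rescale each of $u^L$, $e_n$, $f_n$ by
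\[
g\longmapsto\sqrt{t_n}\,g(a+\sqrt{t_n}\,y,\,t_nt),\qquad0<t\le1.
\]
The rescaled domains exhaust $\RR^2$. By Lemma \ref{lem:uL}, the rescaled $u^L$ converges locally uniformly to $\alpha_aV_t$. By Lemma \ref{lem:duhamel}(b), a subsequence of the rescaled $e_n$ converges locally uniformly on $\RR^2\times(0,1]$. The rescaled $f_n$ have the same limit. Write it as $(d,d_\theta)$, with meridional part $d$ and swirl $d_\theta$. Then $(d,d_\theta)(y_*,1)\ne0$ and, by Fatou's lemma,
\[
\norm{(d,d_\theta)(t)}_{L^{4/3}(\RR^2)}\le t^{1/4},\qquad\norm{(d,d_\theta)(t)}_{L^\infty(\RR^2)}\le t^{-1/2}.
\]

The field $e_n$ solves the Stokes system with force $-\vartheta_n\dv(u^L\otimes f_n+f_n\otimes u^L)$. Test it with the solenoidal fields $\curl(\varphi e_\theta)$ and $\varphi e_\theta$, where $\varphi$ is a fixed test function of the rescaled variables. After rescaling, every term with a factor $1/r$ carries a factor $\sqrt{t_n}$ and disappears in the limit. With $\alpha=\vartheta\alpha_a$ we obtain, in distributions on $\RR^2\times(0,1)$,
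\begin{gather*}
\dv d=0,\qquad(\pa_t-\Delta)\curl d+\alpha\curl\dv(V\otimes d+d\otimes V)=0,\\
(\pa_t-\Delta)d_\theta+\alpha\dv(Vd_\theta)=0.
\end{gather*}
Proposition \ref{prop:liouville} gives $d=0$. The last equation has a smooth divergence-free drift, bounded for $t\ge s>0$. So it does not increase the $L^{4/3}$ norm of bounded solutions, and $\norm{d_\theta(t)}_{L^{4/3}}\le s^{1/4}$ for all $0<s<t$. Hence $d_\theta=0$. This contradiction proves \eqref{product}.
\end{proof}

\subsection{Local existence and uniqueness}
\begin{proof}[Proof of Theorem \ref{theo:local}]
By Lemma \ref{lem:duhamel}, $\norm{I[f\otimes g]}_{X_T}\le C_2\norm f_{X_T}\norm g_{X_T}$. Put $\eps=(4C_1C_2)^{-1}$. By Proposition \ref{prop:error} we can choose $T\le T_0$ with $C_1\norm{I[u^L\otimes u^L]}_{X_T}\le\eps/2$. Then
\[
f\longmapsto(1-\LL)^{-1}\big(I[u^L\otimes u^L]+I[f\otimes f]\big)
\]
is a contraction of the closed ball of radius $\eps$ in $X_T$. Its fixed point solves \eqref{fixed}, so $u=u^L+f$ is a mild solution. For $T'\le T$,
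\[
\norm f_{X_{T'}}\le C_1\norm{I[u^L\otimes u^L]}_{X_{T'}}+\tfrac14\norm f_{X_{T'}}.
\]
Thus $\norm f_{X_{T'}}\to0$ as $T'\to0$, and Lemma \ref{lem:uL} gives \eqref{oseen}.

Now let $u=u^L+f$ and $u'=u^L+f'$ be mild solutions satisfying \eqref{oseen}. Definition \ref{def:mild} implies $[u\otimes u]_T<\infty$, so $f=I[u\otimes u]\in X_T$. Likewise $f'\in X_T$. The difference $h=f-f'$ solves
\[
h-\LL h=I[f\otimes h+h\otimes f'].
\]
By Proposition \ref{prop:linear} and Lemma \ref{lem:duhamel}(a),(c),
\[
\norm h_{X_T}\lesssim\norm h_{X_T}\sup_{t\le T}\sqrt t\,\big(\norm{f(t)}_\infty+\norm{f'(t)}_\infty\big).
\]
The supremum tends to zero with $T$, by \eqref{oseen} and Lemma \ref{lem:uL}. Hence $h=0$ on an initial interval. Afterwards $u$ and $u'$ are bounded, so on bounded time intervals
\[
\norm{h(t)}_{4/3}\lesssim\int_0^t(t-s)^{-1/2}\norm{h(s)}_{4/3}\,ds.
\]
Gronwall's lemma gives $h=0$.
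\end{proof}

\section{Short time structure of $L^1$ solutions}\label{sec:L1}
Here $\DD=\RR^3$ and there is no swirl. We fix an $L^1$ solution with $\sup_t\norm{\w(t)}_1\le M$, and constants may depend on $M$. We rely on two published results.

\begin{theo}[{\cite[Theorem 1.1 and Section 5]{GS15}}]\label{theo:GS}
For $\w_0\in L^1(\Omega)$, equation \eqref{vortmild} has a unique solution in $C([0,\infty);L^1(\Omega))\cap C((0,\infty);L^\infty(\Omega))$ with $\w(0)=\w_0$. If $\norm{\w_0}_1\le M$, then $\norm{\w(t)}_1\le\norm{\w_0}_1$ and $t\norm{\w(t)}_\infty\le C(M)$ for all $t>0$.
\end{theo}

\begin{theo}[\cite{GW}; see also \cite{GGL}]\label{theo:GW}
Let $w\in C((0,T);L^1(\RR^2)\cap L^\infty(\RR^2))$ solve the planar vorticity equation, with velocity given by the Biot--Savart law. If $\sup_t\norm{w(t)}_{L^1}<\infty$ and $w(t)\rightharpoonup\alpha\delta_0$ as $t\to0$, with $\alpha\in\RR$, then $w(t)=\alpha G_t$.
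\end{theo}

\subsection{A priori bounds}
\begin{lem}\label{lem:apriori}
The solution extends to $(0,\infty)$, and $u$ is a mild solution with $u_0=\BS[\mu]$. For $2<q\le\infty$ and $k,l\ge0$,
\begin{equation}\label{bounds}
\norm{u(t)}_q\lesssim t^{\frac1q-\frac12},\qquad\norm{\na^k\pa_t^lu(t)}_{L^\infty(\RR^3)}\lesssim t^{-\frac{1+k}2-l}.
\end{equation}
For $\varphi\in C_c^\infty(\Omega)$,
\begin{equation}\label{trace}
\Big|\int_\Omega\w(t)\varphi\,dx-\int_\Omega\varphi\,d\mu\Big|\lesssim\sqrt t\,\norm{\na\varphi}_\infty+t\,\norm{\pa_z^2\varphi+\pa_r^2\varphi-r^{-1}\pa_r\varphi}_\infty.
\end{equation}
\end{lem}
\begin{proof}
Apply Theorem \ref{theo:GS} from time $s$ and let $s\to0$. This gives the extension and the bound $\norm{\w(t)}_\infty\lesssim1/t$. By \eqref{kt},
\begin{equation}\label{BSplanar}
|u(x,t)|\lesssim\int_\Omega\frac{|\w(y,t)|}{|x-y|}\,dy.
\end{equation}
Splitting this integral at $|x-y|=\sqrt t$ gives the first bound in \eqref{bounds}. Next,
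\begin{equation}\label{velmild}
u(t)=e^{(t-s)\Delta}u(s)-\int_s^te^{(t-\tau)\Delta}\PP\dv(u\otimes u)(\tau)\,d\tau.
\end{equation}
Indeed, both sides are bounded and solenoidal, and they have the same curl by \eqref{vortmild}. Their difference is therefore constant, and it vanishes because it belongs to $L^4(\Omega)$. The second bound in \eqref{bounds} is the smoothing estimate for bounded solutions of \eqref{velmild} \cite[Section 4]{KNSS}, applied from a time comparable to $t$. Testing \eqref{vort} with $\varphi$ gives \eqref{trace}.

It remains to let $s\to0$ in \eqref{velmild}. The integral converges to $I[u\otimes u]$, since $[u\otimes u]_t<\infty$. The first term is $\int_\Omega k_{t-s}(X,y)\w(y,s)\,dy$. By \eqref{kt}, for fixed $X$ the map $h\mapsto k_h(X,\cdot)$ is continuous from $(0,\infty)$ into $C_0(\Omega)$. So \eqref{data} and the $L^1$ bound show that this term tends to $e^{t\Delta}\BS[\mu](X)$.
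\end{proof}

\subsection{No concentration at the axis}
In \cite{GS19} the axis is handled through the adjoint equation. For our purposes an explicit weight is enough.

\begin{lem}\label{lem:axis}
Let $K=\sup_t\sqrt t\norm{u(t)}_\infty$ and $\gamma(\rho)=\rho e^{-(K+1)\rho}$. Then
\[
\int_0^\infty\int_\Omega|\w(x,t)|\,\gamma(r/\sqrt t)\,dx\,\frac{dt}t\le M.
\]
\end{lem}
\begin{proof}
Put $g(\rho)=\int_0^\rho\gamma$ and $\varphi(r,t)=g(r/\sqrt t)$, so that $0\le\varphi\le1$. We have $\gamma'-\gamma/\rho=-(K+1)\gamma$. Hence, with $\rho=r/\sqrt t$,
\[
t\big(\pa_t\varphi+u_r\pa_r\varphi+\pa_r^2\varphi-r^{-1}\pa_r\varphi\big)
=\big(-\rho/2+\sqrt t\,u_r-K-1\big)\gamma(\rho)\le-\gamma(\rho).
\]
By Kato's inequality, $|\w|$ is a distributional subsolution of \eqref{vort} in $\Omega$. Test it on a time interval $[s,t]$ with $\varphi$, cut off at $r\sim\eps$ and at $|x|\sim1/\eps$. Near the axis $\varphi=O(r^2)$ and $\pa_r\varphi=O(r)$. The errors caused by the first cutoff are therefore bounded by $C_s\int_s^t\int_{r\le2\eps}|\w|$, and those caused by the second are $O(\eps)$. Letting $\eps\to0$,
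\[
\int_s^t\int_\Omega|\w|\,\gamma(r/\sqrt\tau)\,dx\,\frac{d\tau}\tau\le\int_\Omega|\w(s)|\varphi(s)\,dx\le M.\qedhere
\]
\end{proof}

\subsection{Limits at the diffusive scale}
\begin{proof}[Proof of Proposition \ref{prop:automatic}]
By Lemma \ref{lem:apriori}, only \eqref{oseen} remains. Let $t_n\to0$ and $x_n=(z_n,r_n)\in\Omega$. We show that $\sqrt{t_n}\,(u-V^\mu)(x_n,t_n)\to0$ along a subsequence.

Let $\mu_n$ be the image of $\mu$ under $x\mapsto(x-x_n)/\sqrt{t_n}$. If $x_n$ leaves every compact subset of $\Omega$, then $|\mu_n|$ tends to zero on bounded sets, because $\mu$ is a finite measure on the open half-plane. If $x_n\to a\in\Omega$, the same is true once the atom at $a$ is removed. Hence, along a subsequence, both $\mu_n$ and its atomic part converge against $C_0(\RR^2)$ to some $\alpha\delta_{y_0}$, where $\alpha=0$ if $r_n\to0$. Since $V_1\in C_0(\RR^2)$,
\[
\sqrt{t_n}\,V^\mu(x_n,t_n)\to\alpha V_1(-y_0).
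\]
We must show that $\sqrt{t_n}\,u(x_n,t_n)$ has the same limit. Passing to a further subsequence, there are two cases.

\emph{Case 1: $r_n/\sqrt{t_n}$ is bounded.} Then $\alpha=0$. For $y\in\Omega$ put
\[
\w_n(y,t)=t_n\,\w\big((z_n,0)+\sqrt{t_n}\,y,\,t_nt\big).
\]
The integral of $|\w_n|\gamma(y_2/\sqrt t)/t$ over $\Omega\times(0,1)$ is the part $t<t_n$ of the convergent integral in Lemma \ref{lem:axis}. It therefore tends to zero. By \eqref{bounds}, the $\w_n$ are uniformly bounded and uniformly Lipschitz on $\Omega\times[1/2,1]$. So $\w_n(\cdot,1)\to0$ locally uniformly in $\Omega$. Now rescale \eqref{BSplanar}. The region $|y|\le R$ contributes $o(1)$, and its complement contributes $O(M/R)$. Hence $\sqrt{t_n}\,u(x_n,t_n)\to0$.

\emph{Case 2: $r_n/\sqrt{t_n}\to\infty$.} Put
\[
u_n(y,t)=\sqrt{t_n}\,u(x_n+\sqrt{t_n}\,y,\,t_nt),\qquad\w_n(y,t)=t_n\,\w(x_n+\sqrt{t_n}\,y,\,t_nt).
\]
By \eqref{bounds}, a subsequence converges in $C^\infty_{\rm loc}(\RR^2\times(0,\infty))$ to a pair $(U,w)$. The terms containing $1/r$ disappear, so
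\[
\pa_tw+\dv(Uw)=\Delta w,\qquad\dv U=0,\qquad\curl U=w.
\]
We also have $\norm{w(t)}_{L^1}\le M$, $\norm{w(t)}_{L^\infty}\lesssim1/t$ and $U(t)\in L^4\cap L^\infty$. Thus $U$ is the planar Biot--Savart field of $w$, since the difference is harmonic and in $L^4$. Duhamel's formula shows that $w\in C((0,\infty);L^1\cap L^\infty)$.

Apply \eqref{trace} to $\varphi((x-x_n)/\sqrt{t_n})$, with $\varphi\in C_c^\infty(\RR^2)$, and let $n\to\infty$. This gives
\[
\Big|\int_{\RR^2}w(t)\varphi\,dy-\alpha\varphi(y_0)\Big|\lesssim\sqrt t\,\norm{\na\varphi}_{L^\infty}+t\,\norm{\Delta\varphi}_{L^\infty}.
\]
By Theorem \ref{theo:GW}, $w(t)=\alpha G_t(\cdot-y_0)$. Therefore $u_n(0,1)\to\alpha V_1(-y_0)$, as required.
\end{proof}

\section{Global solutions}\label{sec:global}
\begin{proof}[Proof of Theorem \ref{theo:container}]
The local solution is bounded for positive times, so it is a strong solution there. We continue it as in \cite{Lad}. The strong solution remains axisymmetric by uniqueness. Let $A$ be the Stokes operator, and take all norms over $\DD$. The planar Ladyzhenskaya inequality on $\Sigma$ gives
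\[
\norm{u\cdot\na u}_{L^2}\lesssim\norm u_{L^2}^{1/2}\norm{\na u}_{L^2}\norm{Au}_{L^2}^{1/2},
\]
and hence
\[
\frac d{dt}\norm{\na u}_{L^2}^2+\norm{Au}_{L^2}^2\lesssim\norm u_{L^2}^2\norm{\na u}_{L^2}^4.
\]
By the energy identity, $\norm u_{L^2}^2\norm{\na u}_{L^2}^2$ is integrable for $t\ge T$. Gronwall's lemma bounds $\norm{\na u}_{L^2}$ there, so the solution is global and smooth.
\end{proof}

\newtheorem*{mainagain}{Theorem \ref{theo:main}}
\begin{mainagain}
Every finite signed measure $\mu$ on $\Omega$ is the initial vorticity of exactly one $L^1$ solution. This solution is global and smooth, satisfies $\norm{\w(t)}_1\le\norm\mu$ and \eqref{oseen}, and depends continuously on $\mu$ under bounded weak convergence.
\end{mainagain}
\begin{proof}
\emph{Uniqueness.} By Proposition \ref{prop:automatic}, the velocities of two $L^1$ solutions with the same $\mu$ are mild solutions with the same data, and both satisfy \eqref{oseen}. They coincide by Theorem \ref{theo:local}.

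\emph{Compactness.} We use the approximation argument of \cite{FS,GS15}. Let $\w_n$ be $L^1$ solutions with $\sup_{n,t}\norm{\w_n(t)}_1\le M$, whose initial vorticities $\mu_n$ converge weakly to $\mu$. By \eqref{bounds}, a subsequence of the velocities converges in $C^\infty_{\rm loc}(\RR^3\times(0,\infty))$. The limit $u$ is axisymmetric, has no swirl and satisfies \eqref{bounds}. Its vorticity satisfies $\norm{\w(t)}_1\le M$ by Fatou's lemma.

The field $u-\BS[\w]$ is bounded, harmonic and in $L^4(\Omega)$, so it vanishes. Equation \eqref{vortmild} passes to the limit by dominated convergence. Together with \eqref{heat}, it shows that $\w$ is continuous on $(0,\infty)$ with values in $L^1\cap L^\infty$. Estimate \eqref{trace} also passes to the limit and gives \eqref{data}. So $\w$ is an $L^1$ solution with initial vorticity $\mu$.

\emph{Existence and continuity.} Choose $\mu_n\in C_c^\infty(\Omega)$ with $\mu_n\rightharpoonup\mu$ and $\norm{\mu_n}\le\norm\mu$. Apply the previous step to the solutions given by Theorem \ref{theo:GS}. This yields a global solution with $\norm{\w(t)}_1\le\norm\mu$. For a general bounded sequence $\mu_n\rightharpoonup\mu$, this bound allows us to use the compactness step again. Uniqueness identifies the limit, so the whole sequence converges.
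\end{proof}

\appendix
\section{Appendix}
\subsection{The equation linearized about the Lamb--Oseen vortex}
All norms and operators here are those of $\RR^2$. The cancellation in Step 4 is due to Gallay and Wayne \cite{GW}. The first three steps show that it applies in our class.

\begin{prop}\label{prop:liouville}
Let $\alpha\in\RR$. Let $d:\RR^2\times(0,1]\to\RR^2$ be continuous and divergence free, with
\[
\norm{d(t)}_{4/3}\lesssim t^{1/4},\qquad\norm{d(t)}_\infty\lesssim t^{-1/2}.
\]
If $\zeta=\curl d$ solves $(\pa_t-\Delta)\zeta+\alpha\curl\dv(V\otimes d+d\otimes V)=0$ in distributions, then $d=0$.
\end{prop}
\begin{proof}
\emph{Step 1: regularity.} For $0<s<t\le1$,
\[
d(t)=e^{(t-s)\Delta}d(s)-\alpha\int_s^te^{(t-\tau)\Delta}\PP\dv(V\otimes d+d\otimes V)\,d\tau.
\]
Indeed, the curl of the difference of the two sides solves the heat equation with zero data, so the difference is harmonic and in $L^{4/3}$. For $h\le1$ the operator $e^{h\Delta}\PP\dv$ gains half a derivative in H\"older spaces, with norm $O(h^{-3/4})$. The field $V$ is smooth and self-similar. Iteration and scaling give
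\[
\norm{\na^kd(t)}_\infty\lesssim t^{-(1+k)/2}\qquad\text{for all }k.
\]
Thus $\zeta$ is a classical solution of
\begin{equation}\label{linvort}
\pa_t\zeta-\Delta\zeta+\alpha\dv(V\zeta+Gd)=0.
\end{equation}
With $q=16/9$, the Gagliardo--Nirenberg inequality gives
\[
\norm{\zeta(t)}_q\lesssim\norm d_{4/3}^{3/4}\norm{\na^4d}_\infty^{1/4}\lesssim t^{-7/16}.
\]

\emph{Step 2: polynomial decay.} As $s\to0$, we have $e^{(t-s)\Delta}\zeta(s)=\curl e^{(t-s)\Delta}d(s)\to0$ in $L^q$. Also $\norm{(V\zeta+Gd)(s)}_q\lesssim s^{-15/16}$ is integrable. Hence
\[
\zeta(t)=-\alpha\int_0^t\na G_{t-s}*(V\zeta+Gd)(s)\,ds.
\]
Put $\lambda_t(y)=1+|y|/\sqrt t$. Then
\[
\lambda_t(y)\le\lambda_s(y')\lambda_{t-s}(y-y'),\qquad|V_s|\lesssim s^{-1/2}\lambda_s^{-1}.
\]
Therefore, for $m\ge0$,
\[
\norm{\lambda_t^{m+1}\zeta(t)}_q\lesssim\int_0^t(t-s)^{-1/2}\big(s^{-1/2}\norm{\lambda_s^m\zeta(s)}_q+s^{-15/16}\big)\,ds.
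\]
By induction, $\norm{\lambda_t^m\zeta(t)}_q\le C_mt^{-7/16}$ for every $m$.

Pass to the variables $\xi=y/\sqrt t$, $\sigma=\log t$, and write $\zeta=t^{-1}W$, $d=t^{-1/2}D$. Equation \eqref{linvort} becomes
\begin{equation}\label{selfsim}
\pa_\sigma W+\alpha V_1\cdot\na W+\alpha D\cdot\na G_1=LW,\qquad L=\Delta+\tfrac12\xi\cdot\na+1,
\end{equation}
for $\sigma\le0$. The functions $D$, $W$ and $\na W$ are uniformly bounded, so
\[
|W(\xi,\sigma)|^{q+2}\lesssim\int_{|\xi'-\xi|<1}|W(\xi',\sigma)|^q\,d\xi'.
\]
Taking $m$ large, we conclude that $|W|\lesssim(1+|\xi|)^{-4}$ uniformly in $\sigma$.

\emph{Step 3: Gaussian decay.} For $|\xi|\ge6$,
\begin{align*}
Le^{-|\xi|^2/5}&=\tfrac15\big(1-\tfrac15|\xi|^2\big)e^{-|\xi|^2/5}\le-e^{-|\xi|^2/5},\\
L|\xi|^{-4}&=\big(16|\xi|^{-2}-1\big)|\xi|^{-4}\le-\tfrac12|\xi|^{-4}.
\end{align*}
The operator $V_1\cdot\na$ annihilates radial functions, and $|D\cdot\na G_1|\lesssim e^{-|\xi|^2/5}$. Consider
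\[
b=Ae^{-|\xi|^2/5}+Ae^{-(\sigma-\sigma_0)/2}|\xi|^{-4}.
\]
For $A$ large and independent of $\sigma_0$,
\[
(\pa_\sigma+\alpha V_1\cdot\na-L)b\ge|\alpha D\cdot\na G_1|\qquad\text{for }|\xi|\ge6,
\]
and $b\ge|W|$ both on $|\xi|=6$ and at $\sigma=\sigma_0$. Both $b$ and $W$ tend to zero at infinity, so the maximum principle gives $|W|\le b$ for $|\xi|\ge6$, $\sigma\ge\sigma_0$. Letting $\sigma_0\to-\infty$, we obtain $|W|\lesssim e^{-|\xi|^2/5}$. In particular,
\[
E(\sigma)=\int\frac{W^2}{G_1}\,d\xi
\]
is bounded on $(-\infty,0]$.

\emph{Step 4: decay of $E$.} Let $\chi(\xi)=\chi_0(\xi/R)$ be a radial cutoff. We have
\[
\Big|\int\chi W\Big|\le\norm D_{4/3}\norm{\na\chi}_4\lesssim R^{-1/2},
\]
so $\int W=0$. Since $D\in L^4$, it is the Biot--Savart field of $W$. Hence
\[
\int W\,\xi\cdot D\,d\xi=-\frac1{2\pi}\iint W(\xi)W(\xi')\frac{\xi\cdot\xi'^\perp}{|\xi-\xi'|^2}\,d\xi\,d\xi'=0
\]
by antisymmetry.

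Put $h=W/G_1$, so that $LW=\dv(G_1\na h)$, and multiply \eqref{selfsim} by $\chi^2h$. The transport term vanishes because $\chi^2/G_1$ is radial. We get
\[
\frac12\frac d{d\sigma}\int G_1\chi^2h^2+\int G_1|\na(\chi h)|^2=\int G_1h^2|\na\chi|^2+\frac\alpha2\int\chi^2W\,\xi\cdot D.
\]
The Gaussian Poincar\'e inequality gives
\[
2\int G_1|\na(\chi h)|^2\ge\int G_1\chi^2h^2-\Big(\int\chi W\Big)^2.
\]
Integrate in $\sigma$ and let $R\to\infty$. This yields
\[
E(\sigma_2)+\int_{\sigma_1}^{\sigma_2}E(\sigma)\,d\sigma\le E(\sigma_1),\qquad\sigma_1<\sigma_2\le0.
\]
So $E$ is nonincreasing. Being bounded, it is also integrable on $(-\infty,0]$. Hence $E\equiv0$, and therefore $W=0$ and $D=0$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Abe} K. Abe. The vorticity equations in a half plane with measures as initial data. \emph{Ann. Inst. H. Poincar\'e C} 38 (2021).
\bibitem{BGH} J. Bedrossian, P. Germain, B. Harrop-Griffiths. Vortex filament solutions of the Navier--Stokes equations. \emph{Comm. Pure Appl. Math.} 76 (2023).
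\bibitem{BM} J. Bedrossian, N. Masmoudi. Existence, uniqueness and Lipschitz dependence for Patlak--Keller--Segel and Navier--Stokes in $\RR^2$ with measure-valued initial data. \emph{Arch. Ration. Mech. Anal.} 214 (2014).
\bibitem{Cottet} G.-H. Cottet. \'Equations de Navier--Stokes dans le plan avec tourbillon initial mesure. \emph{C. R. Acad. Sci. Paris S\'er. I} 303 (1986).
\bibitem{DG} A.-L. Dalibard, Th. Gallay. Viscous evolution of a point vortex in a half-plane. Preprint, 2026.
\bibitem{FS} H. Feng, V. \v{S}ver\'ak. On the Cauchy problem for axi-symmetric vortex rings. \emph{Arch. Ration. Mech. Anal.} 215 (2015).
\bibitem{FLT} G. Furioli, P. G. Lemari\'e-Rieusset, E. Terraneo. Unicit\'e dans $L^3(\RR^3)$ et d'autres espaces fonctionnels limites pour Navier--Stokes. \emph{Rev. Mat. Iberoam.} 16 (2000).
\bibitem{GG} I. Gallagher, Th. Gallay. Uniqueness for the two-dimensional Navier--Stokes equation with a measure as initial vorticity. \emph{Math. Ann.} 332 (2005).
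\bibitem{GGL} I. Gallagher, Th. Gallay, P.-L. Lions. On the uniqueness of the solution of the two-dimensional Navier--Stokes equation with a Dirac mass as initial vorticity. \emph{Math. Nachr.} 278 (2005).
\bibitem{GS15} Th. Gallay, V. \v{S}ver\'ak. Remarks on the Cauchy problem for the axisymmetric Navier--Stokes equations. \emph{Confluentes Math.} 7 (2015).
\bibitem{GS19} Th. Gallay, V. \v{S}ver\'ak. Uniqueness of axisymmetric viscous flows originating from circular vortex filaments. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).
\bibitem{GW} Th. Gallay, C. E. Wayne. Global stability of vortex solutions of the two-dimensional Navier--Stokes equation. \emph{Comm. Math. Phys.} 255 (2005).
\bibitem{GH23} F. Gancedo, A. Hidalgo-Torn\'e. On the Cauchy problem for 3D Navier--Stokes helical vortex filament. arXiv:2311.15413.
\bibitem{GH26} F. Gancedo, A. Hidalgo-Torn\'e. Global well-posedness of the 3D Navier--Stokes equations with helical $L^1$ vorticity. arXiv:2609.05193.
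\bibitem{Giga} Y. Giga. Analyticity of the semigroup generated by the Stokes operator in $L_r$ spaces. \emph{Math. Z.} 178 (1981).
\bibitem{GM} Y. Giga, T. Miyakawa. Navier--Stokes flow in $\RR^3$ with measures as initial vorticity and Morrey spaces. \emph{Comm. Partial Differential Equations} 14 (1989).
\bibitem{GMO} Y. Giga, T. Miyakawa, H. Osada. Two-dimensional Navier--Stokes flow with measures as initial vorticity. \emph{Arch. Ration. Mech. Anal.} 104 (1988).
\bibitem{KNSS} G. Koch, N. Nadirashvili, G. Seregin, V. \v{S}ver\'ak. Liouville theorems for the Navier--Stokes equations and applications. \emph{Acta Math.} 203 (2009).
\bibitem{Lad} O. A. Ladyzhenskaya. Unique global solvability of the three-dimensional Cauchy problem for the Navier--Stokes equations in the presence of axial symmetry. \emph{Zap. Nauchn. Sem. LOMI} 7 (1968).
\bibitem{LR} P. G. Lemari\'e-Rieusset. \emph{Recent Developments in the Navier--Stokes Problem}. Chapman \& Hall/CRC, 2002.
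\bibitem{LL} G. L\'evy, Y. Liu. Uniqueness of axisymmetric viscous flows originating from positive linear combinations of circular vortex filaments. Preprint, 2018.
\bibitem{MTL} A. Mahalov, E. S. Titi, S. Leibovich. Invariant helical subspaces for the Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.} 112 (1990).
\bibitem{MY} T. Miyakawa, M. Yamada. Planar Navier--Stokes flows in a bounded domain with measures as initial vorticities. \emph{Hiroshima Math. J.} 22 (1992).
\bibitem{Simon} L. Simon. Schauder estimates by scaling. \emph{Calc. Var. Partial Differential Equations} 5 (1997).
\bibitem{UY} M. R. Ukhovskii, V. I. Yudovich. Axially symmetric flows of ideal and viscous fluids filling the whole space. \emph{J. Appl. Math. Mech.} 32 (1968).
\end{thebibliography}

\end{document}
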